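\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,enumerate}

\newcounter{stmt}[section]
\renewcommand{\thestmt}{\thesection.\arabic{stmt}}
\newenvironment{thm}[1]{\par\medskip\noindent\refstepcounter{stmt}%
\textbf{\thestmt. #1.}\ \itshape}{\par\medskip}
\newcommand{\parit}[1]{\par\medskip\noindent\textit{#1}}
\newcommand{\parbf}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\qeds}{\qed\par\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\cosec}{cosec}
\DeclareMathOperator{\inj}{inj}

\begin{document}

\title{Smoothing polyhedral spaces of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact Euclidean, spherical or hyperbolic polyhedral
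Alexandrov space is a limit of Riemannian orbifolds with the same lower bound on
cosectional curvature. Manifolds of the same dimension suffice exactly when all
links are spheres.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{$\kappa$-polyhedral space} is a finite connected simplicial complex glued
from simplices of constant curvature $\kappa$, with the induced length metric.
The \emph{link} $L_\sigma$ of a simplex $\sigma$ is the space of unit directions
normal to $\sigma$.

Let $I$ be the curvature tensor of the unit sphere. A Riemannian metric has
\emph{cosectional curvature at least $\kappa$}, briefly $\cosec\ge\kappa$, if at
each point $\Rm-\kappa I$ is a sum of squares of decomposable 2-forms. In this
case the curvature operator, and hence the sectional curvature, is at least
$\kappa$.

\begin{thm}{Main Theorem}\label{thm:main}
Let $\kappa\in\RR$, and let $P$ be a $\kappa$-polyhedral space of dimension
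$n\ge2$ with curvature at least $\kappa$ in the sense of Alexandrov. Then $P$ is
the underlying space of a smooth orbifold $\cO$ with the following properties.
\begin{enumerate}[(a)]
\item There are Riemannian metrics on $\cO$ with $\cosec\ge\kappa$ whose distance
functions converge uniformly to that of $P$.
\item If $\kappa=0$, then there is a Ricci flow $g(t)$, $0<t<T$, on $\cO$ with
$\cosec\ge0$ and $|\Rm|\le C/t$ whose distance functions converge uniformly to
that of $P$ as $t\to0$.
\item All local groups of $\cO$ are trivial if and only if every link of $P$ is
homeomorphic to a sphere. If some link is not a sphere, then $P$ is not a
Gromov--Hausdorff limit of closed Riemannian $n$-manifolds with a common lower
bound on sectional curvature.
\end{enumerate}
\end{thm}

Lebedeva, Matveev, Petrunin and Shevchishin \cite{LMPS} constructed the smoothing
for $n=3$ and $\kappa=0$. The case $\kappa=0$ of (a) proves their Smoothing
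Conjecture. The obstruction in (c) is due to Kapovitch \cite{kapovitch}; that it
is the only obstruction was expected in \cite{LMPS}.

\parit{Sketch.}
By induction on the dimension, the links of $P$ can be smoothed. It follows that
the normal cone of each simplex is a finite quotient of a cone from which an
expanding Ricci soliton emerges (Proposition~\ref{prop:cones}). These solitons
smooth $P$ locally, and the problem is to make them fit together.

Proposition~\ref{prop:locality} shows that they fit automatically: on overlaps
they differ by less than any power of $t$. To prove it, we use the harmonic map
heat flow to get 1-Lipschitz maps in both directions between two such flows, and
then compare volumes.

A partition of unity now gives an approximate Ricci flow. For $\kappa=0$ we
correct it to an exact one. For $\kappa=\pm1$ we smooth the Euclidean or
Lorentzian cone over $P$ away from its tip, and take a hypersurface in it. When
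$\kappa=-1$, this loses a bounded amount of curvature, which we recover by a small
conformal change.

\section{Remarks and motivations}

\parit{The curvature condition.}
Cosectional curvature comes from Petrunin's work on the opposite approximation
problem \cite{petrunin}. He showed that a Riemannian manifold which is a Lipschitz
limit of nonnegatively curved polyhedral spaces has $\cosec\ge0$, and that every
closed manifold with $\cosec>0$ is such a limit. From dimension 5 on, the condition
$\cosec\ge0$ is strictly stronger than nonnegativity of the curvature operator.

Orbifolds are needed even if $P$ is a topological manifold. The double spherical
suspension over the Poincar\'e homology sphere is an example; compare \cite{LMPS}.

\parit{Earlier work.}
The question in \cite{LMPS} on the existence time of Ricci flow was answered by
Bamler, Cabezas-Rivas and Wilking \cite{BCRW}. To apply their theorem to $P$, one
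must already have smooth approximations with some lower curvature bound.

Expanding solitons coming out of cones were constructed by Schulze and Simon
\cite{SS} and by Deruelle \cite{deruelle}. The idea of using them as local models
for a flow from a singular space is that of Gianniotis and Schulze \cite{GS}. They
treated isolated conical singularities and allowed orbifold points. Lavoyer
\cite{lavoyer} treated singularities along a closed curve. Chan, Lai and Lee
\cite{CLL} smoothed polyhedral metrics obtained by iterated suspension. We also
recall an announcement by Bamler and Cabezas-Rivas on smoothing Euclidean
polyhedral spaces by Ricci flow. We have no text with which to confirm it or to
judge its overlap with the case $\kappa=0$, and nothing from it is used here.

Uniqueness and stability of flows from singular data are studied by Flower
\cite{flower}, by Flower, Lee and Schulze \cite{FLS}, and by Chan, Lavoyer and Lee
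\cite{CLaL}. Proposition~\ref{prop:locality} is a local statement of this kind, for
initial spaces that agree only on an open set. The computation in
Lemma~\ref{lem:short} is of the type used by Lee and Tam \cite{LT} and by Lee and
Wan \cite{LW}. Lemma~\ref{lem:ell} is modelled on the main inequality of
\cite{BCRW}. The invariance of $\cosec\ge0$ under Ricci flow was noted by B\"ohm
and Wilking \cite{BW}.

\parit{What remains open.}
It is also asked in \cite{LMPS} whether each compact 3-dimensional Alexandrov
space that is a manifold can be smoothed with the same curvature bound $\kappa$.
The Main Theorem gives this for $\kappa$-polyhedral spaces, for every $\kappa$. We
do not settle it for general Alexandrov spaces.

\section{Preliminaries and notations}

A map is \emph{short} if it is 1-Lipschitz. The scalar curvature is denoted by
$\Sc$. Constants $C$ may change from line to line, but do not depend on $t$. We
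write $O(t^\infty)$ for a quantity that is $O(t^N)$ for every $N$ as $t\to0$. For
orbifolds and parabolic equations on them, see \cite{KL}.

\parbf{Cosectional curvature.}
Let $\cC$ be the cone of sums of squares of decomposable 2-forms. Write
$R\succeq R'$ if $R-R'\in\cC$. The cone $\cC$ is closed, convex, and preserved by
pullback under linear maps. Its dual consists of the curvature tensors with
$\Sec\ge0$. The dual contains no line, so $\cC$ has interior points. Averaging one
of them over the orthogonal group shows that $I$ is an interior point.

For symmetric bilinear forms $a$ and $b$, let $a\wedge b$ be half of their
Kulkarni--Nomizu product; so $g\wedge g=I$. If both are diagonal in an orthonormal
basis, then
\begin{equation}\label{eq:wedge}
a\wedge b=\sum_{i<j}\tfrac12(a_ib_j+a_jb_i)\,(e^i\wedge e^j)^2.
\end{equation}

On a Riemannian manifold, set $\ell=\min\{s\ge0:\Rm+sI\in\cC\}$. By duality, $\ell$
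is the positive part of the maximum of $-\langle S,\Rm\rangle$ over the compact set
of curvature tensors $S$ with $\Sec\ge0$ and $\langle S,I\rangle=1$. In particular,
$\ell$ is locally semiconvex and $\ell\le C|\Rm|$.

\begin{thm}{Lemma}\label{lem:ell}
Along any Ricci flow we have $(\partial_t-\Delta)\ell\le C|\Rm|\,\ell$, where $C$
depends only on the dimension. If the curvature operator is nonnegative, then
$(\partial_t-\Delta)\ell\le\Sc\cdot\ell$. Both inequalities hold in the sense of
barriers and of distributions.
\end{thm}

\parit{Proof.}
In moving frames, $(\partial_t-\Delta)\Rm=2Q(\Rm,\Rm)$, where
$Q(R,T)=\frac12(RT+TR)+R\#T$. Moreover $Q(R,I)=\Ric(R)\wedge g$; see
\cite[Lemma 2.1]{BW}.

Suppose that $R$ is a nonnegative curvature operator, $T\in\cC$, $S$ has
$\Sec\ge0$, and $\langle S,T\rangle=0$. We claim that
\begin{equation}\label{eq:Q}
\langle S,Q(R,T)\rangle\ge0.
\end{equation}
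By linearity we may assume that $T=\omega^2$, where $\omega=x\wedge y$ and
$S(\omega,\omega)=0$. Write $R=\sum\eta_j^2$, and regard the 2-forms $\eta_j$ as
skew operators. The Bianchi identity gives $R\omega=\sum\eta_jx\wedge\eta_jy$.
Also $R\#T=\frac12\sum[\eta_j,\omega]^2$. Therefore
\[2\langle S,Q(R,T)\rangle=\sum_j\Bigl(2S(\omega,\eta_jx\wedge\eta_jy)
+S([\eta_j,\omega],[\eta_j,\omega])\Bigr).\]
The $j$-th term is the coefficient of $s^2$ in $S(\omega_s,\omega_s)$, where
$\omega_s=(x+s\eta_jx)\wedge(y+s\eta_jy)$. This polynomial is nonnegative and
vanishes at $0$, so \eqref{eq:Q} follows.

At a point where $\ell=0$, the zero function is a lower barrier. At a point where
$\ell>0$, take a maximizing $S$ and extend it by parallel transport. Then
$-\langle S,\Rm\rangle$ is a lower barrier, and we have to bound
$-2\langle S,Q(\Rm,\Rm)\rangle$ from above. Put $T=\Rm+\ell I$. Inequality
\eqref{eq:Q} with $R=T$ gives the bound $C|\Rm|\,\ell$. If the curvature operator
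is nonnegative, then \eqref{eq:Q} with $R=\Rm$ gives the bound
$2\ell\langle S,\Ric\wedge g\rangle$. By \eqref{eq:wedge}, this is at most
$\Sc\cdot\ell$. The distributional statements follow by semiconvexity.
\qeds

\parbf{Tame flows.}
A complete Ricci flow $(M,g(t))$, $t>0$, on a connected manifold will be called
\emph{tame} if
\[\Sec\ge0,\qquad|\Rm|\le C/t,\qquad\inj\ge\sqrt t/C.\]
Shi's estimates \cite{shi} give $|\nabla^k\Rm|\le C_kt^{-1-k/2}$. Hamilton's
distance estimate \cite[Section 17]{hamilton} shows that the distance functions
$d_t$ satisfy
\begin{equation}\label{eq:dist}
d_t\le d_s\le d_t+C\sqrt t\qquad\text{for}\quad s\le t.
\end{equation}
So they converge uniformly, as $t\to0$, to a proper length metric $d_0$ which
induces the topology of $M$. We call $(M,d_0)$ the \emph{initial space}.

A family of smooth tensor fields depending on $t$ is \emph{moderate} if, locally
in fixed coordinates, each spatial derivative of order $k\ge0$ is $O(t^{-N_k})$
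for some $N_k$. It is \emph{negligible} if all these derivatives are
$O(t^\infty)$. We write $a\approx b$ if $a-b$ is negligible. By interpolation, a
moderate family whose local $L^1$-norms are $O(t^\infty)$ is negligible.

For a tame flow, $g(t)$ and its inverse are moderate. Indeed,
$g(1)\le g(t)\le t^{-C}g(1)$ for $t\le1$. The time derivative of the Christoffel
symbols has the form $g^{-1}*\nabla\Ric$, so Shi's estimates bound their
derivatives by induction on the order. Hence both notions can equally be defined
using the norms and covariant derivatives of $g(t)$.

\begin{thm}{Lemma}\label{lem:heat}
Let $w_0$ be a bounded $\Lambda$-Lipschitz function on the initial space of a tame
flow. There is a unique bounded solution of $\partial_tw=\Delta w$ that converges
uniformly to $w_0$ as $t\to0$. It satisfies
\[|\nabla w|\le\Lambda,\qquad|\nabla^{k+1}w|\le C_k\Lambda t^{-k/2},\qquad
|w-w_0|\le C\Lambda\sqrt t.\]
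If $w_0$ vanishes on an open set $U$, then $w\approx0$ on $U$.
\end{thm}

We call $w$ the \emph{heat extension} of $w_0$. It depends linearly and
monotonically on $w_0$.

\parit{Proof.}
The function $x\mapsto\inf_y\{w_0(y)+\Lambda d_s(x,y)\}$ is $\Lambda$-Lipschitz for
$d_s$. By \eqref{eq:dist}, it is $C\Lambda\sqrt s$-close to $w_0$. Use it as
initial value at time $s$. The gradient bound persists because
$(\partial_t-\Delta)|\nabla w|^2=-2|\nabla^2w|^2$. Interior estimates give the
higher bounds, and $|\partial_tw|\le C\Lambda/\sqrt{t-s}$. Now let $s\to0$.
Uniqueness follows from the maximum principle.

Let $\rho$ be the heat extension of $\min\{1,d_0(\cdot,M\setminus U)\}$. Since
$|\nabla\rho|\le1$, the function $e^{a^2t-a\rho}$ is a supersolution for each
$a>0$. Thus $|w|\le e^{a^2t-a\rho}\sup|w_0|$. Taking $a=t^{-1/2}$ proves the last
statement.
\qeds

\parbf{Expanders.}
An \emph{expander} will mean a complete connected manifold $(E^m,g)$ with bounded
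nonnegative curvature operator, together with a function $u$ such that
$\nabla^2u=g+2\Ric$. Add a constant to $u$ so that the standard soliton identity
reads $|\nabla u|^2+4\Sc=2u$. Let $p$ be the minimum point of $u$, and let
$\delta_\lambda$ be the flow of $\nabla u$ for time $\log\lambda$. Put
\[g(t)=t\,\delta_{1/\sqrt t}^*\,g,\qquad u_t=t\,u\circ\delta_{1/\sqrt t}.\]
Then $g(t)$ is a Ricci flow, and the $g(t)$-gradient of $u_t$ does not depend on
$t$. With respect to $g(t)$ we have
\begin{equation}\label{eq:soliton}
\nabla^2u_t=g(t)+2t\Ric,\qquad|\nabla u_t|^2=2u_t-4t^2\Sc,\qquad
\partial_tu_t=2t\Sc.
\end{equation}

Assume that this flow is tame. Its initial space is the asymptotic cone of $(E,g)$,
with tip $p$. Write $r=d_0(p,\cdot)$. The first two identities give
\begin{equation}\label{eq:u-d}
d_t(p,\cdot)\le\sqrt{2u_t}\le d_t(p,\cdot)+C\sqrt t.
\end{equation}
Then the third gives
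\begin{equation}\label{eq:u-r}
u_t=\tfrac12r^2+\int_0^t2s\Sc_{g(s)}\,ds=\tfrac12r^2+O(t).
\end{equation}
The map $\delta_\lambda$ fixes $p$ and multiplies $d_0$ by $\lambda$. So $r$ grows
at rate $r$ along the integral curves of $\nabla u$. By \eqref{eq:soliton}, their
$d_0$-speed is at most $r$. Hence they are radial, and $\delta_\lambda$ is the
dilation of the cone.

\parbf{Four known theorems.}
The first is due to B\"ohm and Wilking; see Theorem~1, the remark following it, and
Proposition~5.2 in \cite{BW}.

\begin{thm}{Theorem}\label{thm:BW}
A compact Riemannian orbifold of dimension at least $3$ with positive curvature
operator is diffeomorphic to a quotient of the round sphere by a finite group of
isometries.
\end{thm}

The second is \cite[Theorem 1.3]{deruelle}. The rate of convergence and the
classical case of a circle are recalled in the introduction of that paper.

\begin{thm}{Theorem}\label{thm:deruelle}
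Let $S$ be a closed simply connected manifold of dimension at least $2$ with
curvature operator at least $1$, or a circle of length at most $2\pi$. Then there
is an expander asymptotic to the Euclidean cone over $S$. In suitable coordinates
at infinity, the $k$-th derivatives of the difference of the two metrics are
$O(r^{-2-k})$.
\end{thm}

The third is a special case of \cite[Theorem 1]{BCRW}. The flow in it is the unique
complete flow of bounded curvature \cite{CZ}.

\begin{thm}{Theorem}\label{thm:BCRW}
Let $M^m$ be complete, with bounded nonnegative curvature operator. Suppose that
all its unit balls have volume at least $v>0$. Then its Ricci flow exists and
satisfies $|\Rm|\le C/t$ on $(0,T]$, where $C$ and $T$ depend only on $m$ and $v$.
\end{thm}

The fourth is due to Kapovitch \cite{kapovitch}.

\begin{thm}{Theorem}\label{thm:kapovitch}
In a noncollapsed limit of closed Riemannian manifolds with a common lower bound on
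sectional curvature, all iterated spaces of directions are homeomorphic to spheres.
\end{thm}

\section{The proofs}

The Main Theorem will be deduced from the next two propositions.

\begin{thm}{Proposition}\label{prop:locality}
Let $(M,g(t))$ and $(M',g'(t))$ be tame flows of the same dimension. Let
$\iota\colon U\to U'$ be an isometry between open subsets of their initial spaces.
Assume that $\iota$ and $\iota^{-1}$ extend to short maps with bounded images
between the initial spaces. Then $\iota$ is a diffeomorphism, and
$\iota^*g'(t)\approx g(t)$ on $U$.
\end{thm}

Such extensions exist near conical points. Namely, suppose that $\iota$ is an
isometry between balls of radius $3\rho$, each isometric to a ball about the tip of
a Euclidean cone. The radial map
\begin{equation}\label{eq:fold}
(r,\theta)\mapsto\bigl(\max\{0,\min\{r,2\rho-r\}\},\theta\bigr)
\end{equation}
is short. It is the identity for $r\le\rho$ and constant for $r\ge2\rho$. Compose
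it with $\iota^{\pm1}$ and extend by a constant. We see that the proposition applies
to the balls of radius $\rho$.

\begin{thm}{Proposition}\label{prop:cones}
Let $S_j$ be closed simply connected manifolds of dimension $m-1\ge2$ with
$\cosec\ge1$. Suppose that they converge without collapse to a space $S$. Then there
is a tame expander with $\cosec\ge0$ whose initial space is the Euclidean cone over
$S$, with tip $p$.
\end{thm}

We begin by showing that short maps between initial spaces survive the flow.

\begin{thm}{Lemma}\label{lem:short}
Let $(M,g(t))$ and $(M',g'(t))$ be tame flows of the same dimension. Let
$f\colon(M,d_0)\to(M',d'_0)$ be a short map with bounded image. Then there is a
solution $f_t\colon(M,g(t))\to(M',g'(t))$ of the harmonic map heat flow such that
each $f_t$ is short and
\[|\nabla^kdf_t|\le C_kt^{-k/2},\qquad d'_0(f_t(x),f(x))\le C\sqrt t.\]
\end{thm}

\parit{Proof.}
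Fix $s>0$. Take a bounded neighborhood of the closure of $f(M)$ in $(M',g'(s))$,
and embed it isometrically in $\RR^N$ by Nash's theorem. Since $d'_s\le d'_0$, the
map $f\colon M\to\RR^N$ is short. Apply Lemma~\ref{lem:heat} to
$\langle f,a\rangle$ for all unit vectors $a$. It shows that the heat extension of
$f$ at time $\eps$ is short for $g(\eps)$, and that it tends uniformly to $f$ as
$\eps\to0$. Compose it with the nearest point projection to the submanifold. For
sufficiently small $\eps<s$ we get a short map
\[F_0\colon(M,(1+s)g(\eps))\to(M',g'(s))\]
that is $s$-close to $f$ and has bounded derivatives of all orders.

Run the harmonic map heat flow $F_t$ from $F_0$. On the domain use the Ricci flow
$(1+s)g(\eps+\frac t{1+s})$, and on the target use $g'(s+t)$. Both have bounded
geometry up to $t=0$, so the solution exists as long as $|dF_t|$ stays bounded.

Let $\lambda_1\ge\lambda_2\ge\dots$ be the singular values of $dF_t$. Choose
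orthonormal bases with $dF_t(e_k)=\lambda_ke'_k$, and let $K'_{1k}$ be the
sectional curvature of the target on $e'_1\wedge e'_k$. In the Bochner formula for
the pullback metric, the Ricci curvature of the domain cancels against the time
derivative of the domain metric. The time derivative of the target metric
contributes $-2\lambda_1^2\Ric'(e'_1,e'_1)$. Dropping the nonpositive gradient
term, we obtain, in the sense of barriers,
\[(\partial_t-\Delta)\lambda_1^2
\le2\lambda_1^2\sum_{k>1}K'_{1k}\lambda_k^2-2\lambda_1^2\Ric'(e'_1,e'_1)
=2\lambda_1^2\sum_{k>1}K'_{1k}(\lambda_k^2-1).\]
Since $0\le K'_{1k}\le C/s$, the right side is at most
$\frac Cs\lambda_1^2\max\{\lambda_1^2-1,0\}$. By the maximum principle,
$\lambda_1\le1$ is preserved. So $F_t$ exists for all $t$ and is short.

Both flows have bounded geometry at the scale $\sqrt t$, uniformly in $s$. Interior
estimates therefore give $|\nabla^kdF_t|\le C_kt^{-k/2}$. In particular
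$|\partial_tF_t|\le C/\sqrt t$. The target metric is nonincreasing in time, so
$d'_{s+t}(F_t,F_0)\le C\sqrt t$. It remains to use \eqref{eq:dist} and pass to a
subsequential limit as $s\to0$.
\qeds

\parit{Proof of Proposition~\ref{prop:locality}.}
Identify $U$ and $U'$ as metric spaces. Apply Lemma~\ref{lem:short} to the two
extensions, obtaining $f_t\colon M\to M'$ and $f'_t\colon M'\to M$. Let
$J,J'\in[0,1]$ be the absolute values of their Jacobians, and let $\mu_t,\mu'_t$ be
the volume measures. For open $V\Subset U$, set
\[D_V(t)=\int_V(1-J)\,d\mu_t+\int_V(1-J')\,d\mu'_t.\]
By volume comparison, $\mu_t(V)$ and $\mu'_t(V)$ are bounded; hence so is $D_V$. We
claim that for $U_0\Subset U_3\Subset U$ and small $t$,
\begin{equation}\label{eq:gain}
D_{U_0}(t)\le C\int_0^t\frac{D_{U_3}(s)}{\sqrt s}\,ds+O(t^\infty).
\end{equation}

Choose open sets $U_0\Subset U_1\Subset U_2\Subset U_3$. Let $w_0\ge0$ be a
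Lipschitz function that equals $1$ on $U_0$ and has compact support in $U_1$. Let
$w$ and $w'$ be its heat extensions on $M$ and $M'$. Since $f_t$ solves the
harmonic map heat flow, the chain rule gives
\[(\partial_t-\Delta)(w'\circ f_t)=\sum_k(1-\lambda_k^2)\,\nabla^2w'(e'_k,e'_k).\]
Here $\lambda_k$ and $e'_k$ refer to $df_t$. We have $0\le1-\lambda_k^2\le2(1-J)$,
so the right side has absolute value at most $C(1-J)/\sqrt t$.

Fix a smooth function $\chi\colon M\to[0,1]$ that equals $1$ on $U_2$ and has
compact support in $U_3$. Put $v=\chi\cdot(w'\circ f_t-w)$. By
Lemmas~\ref{lem:heat} and~\ref{lem:short}, both $w$ and $w'\circ f_t$ are negligible
near the support of $d\chi$. Hence
\[|(\partial_t-\Delta)v|\le C\chi\,(1-J)/\sqrt t+O(t^\infty).\]
Further, $v\to0$ uniformly as $t\to0$, and $\mu_t$ is nonincreasing in $t$.
Integrating Kato's inequality, we get
\begin{equation}\label{eq:v}
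\int|v|\,d\mu_t\le C\int_0^t\frac{D_{U_3}(s)}{\sqrt s}\,ds+O(t^\infty).
\end{equation}

On $U$ the maps $f_t$ converge uniformly to the homeomorphism $\iota$. By the local
degree mod 2, we have $f_t(U_2)\supset U_1$ for small $t$. So the area formula gives
\[\int_{U_1}w'\,d\mu'_t\le\int\chi\,(w'\circ f_t)\,J\,d\mu_t
\le\int_{U_3}wJ\,d\mu_t+\int|v|\,d\mu_t.\]
On the left we may replace $U_1$ by $U_3$, at the cost of $O(t^\infty)$. Add the
same inequality with the roles of the two flows exchanged. It follows that
\[\int_{U_3}w\,(1-J)\,d\mu_t+\int_{U_3}w'\,(1-J')\,d\mu'_t\]
satisfies the bound in \eqref{eq:v}. For small $t$ we have $w,w'\ge\frac12$ on
$U_0$. This proves \eqref{eq:gain}.

By \eqref{eq:gain} and induction on $k$, we have $D_V(t)=O(t^{k/2})$ for all
$V\Subset U$ and all $k$. The tensor $g(t)-f_t^*g'(t)$ is moderate, and its norm is
at most $C(1-J)$. Therefore it is negligible on $U$.

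In particular, on each $V\Subset U$ the map $f_t$ is a local diffeomorphism for
small $t$. So $\nabla df_t$ is the image under $df_t$ of the difference of the
Levi-Civita connections of $f_t^*g'(t)$ and $g(t)$. Thus $\nabla df_t$ is
negligible, and so is its trace $\partial_tf_t$. Integrate in $t$, using fixed
coordinates on $M$ and $M'$. We find that $\iota$ is smooth and $f_t\approx\iota$.
As $g'(t)$ is moderate, $\iota^*g'(t)\approx f_t^*g'(t)\approx g(t)$. By symmetry,
$\iota^{-1}$ is smooth as well.
\qeds

\parit{Proof of Proposition~\ref{prop:cones}.}
Let $E_j$ be the expander given by Theorem~\ref{thm:deruelle} for $S_j$. First we
show that it has $\cosec\ge0$.

Away from the tip, the curvature tensor of the cone over $S_j$ is the pullback of
$r^2(\Rm_{S_j}-I)$, which lies in $\cC$. So $\ell=O(r^{-4})$ at infinity of $E_j$.
For the self-similar flow, Lemma~\ref{lem:ell} reads
\[\Delta\ell+\tfrac12\langle\nabla u,\nabla\ell\rangle+(1+\Sc)\,\ell\ge0.\]
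Test this against $e^{-au}$ with $a>0$; this function has Gaussian decay. Since
$\Delta u=m+2\Sc$ and $|\nabla u|^2\le2u$, we get
\begin{align*}
0&\le\int\ell e^{-au}\Bigl((a^2+\tfrac a2)|\nabla u|^2-a(m+2\Sc)-\tfrac m2+1\Bigr)\\
&\le(2a+1)\int\ell e^{-au}\bigl(au-\tfrac m2+1\bigr).
\end{align*}
This says that the nonnegative function $a\mapsto a^{m/2-1}\int\ell e^{-au}$ is
nonincreasing. It tends to $0$ as $a\to0$, because $m\ge3$, $\ell=O(r^{-4})$, and
volume growth is at most Euclidean. Therefore $\ell\equiv0$.

The volumes of $S_j$ are bounded below. By volume comparison, each $\rho$-ball in
$E_j$ has volume at least $v\rho^m$, with $v>0$ independent of $j$ and $\rho$.
Theorem~\ref{thm:BCRW} and self-similarity give $|\Rm|\le C/t$ for all $t>0$. The
curvature and volume bounds give $\inj\ge\sqrt t/C$. So the flows are tame,
uniformly in $j$.

At the minimum points $p_j$, the values $u_j(p_j)=2\Sc(p_j)$ are bounded. The
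Hessians of $u_j$ are bounded together with all their derivatives. Hence a
subsequence of $(E_j,g_j,u_j,p_j)$ converges smoothly to a tame expander with
$\cosec\ge0$. Since \eqref{eq:dist} is uniform in $j$, its initial space is the
pointed limit of the cones over $S_j$.
\qeds

One more lemma is needed to compare two branched covers.

\begin{thm}{Lemma}\label{lem:lift}
Let finite groups $\Gamma$ and $\Gamma'$ act isometrically on the initial spaces of
$m$-dimensional tame flows $M$ and $M'$, with quotient maps $\pi$ and $\pi'$.
Suppose that an open set $Y\subset M/\Gamma$ is identified isometrically with an
open set in $M'/\Gamma'$. Suppose that both actions are free over $Y\setminus Z$,
where $Z$ is closed in $Y$, has Hausdorff dimension at most $m-3$, and is empty if
$m\le2$.

If $\pi(x)=\pi'(x')\in Y$, then there is an isometry $\iota$ between small balls
about $x$ and $x'$ such that $\iota(x)=x'$ and $\pi'\circ\iota=\pi$.
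\end{thm}

\parit{Proof.}
The set $\pi^{-1}Z$ has dimension at most $m-3$ for $d_0$, and hence for the
Riemannian distance $d_1\le d_0$. By general position, its removal leaves connected
open sets connected, and simply connected ones simply connected.

Take a small ball about $\pi'(x')$ whose preimage under $\pi'$ is a disjoint union
of balls about the points of $\Gamma'x'$. Let $B'$ be the one about $x'$. For a
small coordinate ball $N\ni x$, covering theory lifts $\pi$ to a map
$\iota\colon N\setminus\pi^{-1}Z\to B'$.

Let $\xi\in N$. A small connected neighborhood of $\xi$, with $\pi^{-1}Z$ removed,
is connected. So it is mapped close to a single point of the finite set
$\pi'^{-1}(\pi(\xi))$. Thus $\iota$ extends continuously to $N$, and $\iota(x)=x'$.

Construct $\iota'$ in the opposite direction in the same way. On a connected
neighborhood of $x$, the map $\iota'\circ\iota$ covers the identity. By uniqueness
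of lifts and by density, it agrees there with an element of $\Gamma$. Hence $\iota$
is injective near $x$, and open by invariance of domain. Quotient maps by finite
isometry groups preserve lengths of curves. Therefore so does $\iota$, and it is an
isometry on a small ball.
\qeds

\parit{Proof of Main Theorem.}
After rescaling, $\kappa\in\{-1,0,1\}$. Assume for now that $P$ has no boundary. We
use induction on $n$. Along with the theorem, we prove that \emph{all points of
$\cO$ with nontrivial local group lie in simplices of codimension at least $3$}.
The case $n=2$ will not use the induction hypothesis.

\parit{Local models.}
Let $\sigma$ be a simplex of codimension $m$. Denote by $K_\sigma$ the Euclidean
cone over $L_\sigma$, and by $Z_\sigma$ the union of its faces of codimension at
least $3$. We claim that
\[K_\sigma=(E_\sigma,d_0)/\Gamma_\sigma,\]
where $E_\sigma$ is a tame expander with $\cosec\ge0$, and $\Gamma_\sigma$ is a
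finite isometry group that fixes the tip and acts freely over
$K_\sigma\setminus Z_\sigma$.

If $m\le1$, then $K_\sigma=\RR^m$. If $m=2$, then $L_\sigma$ is a circle of length
at most $2\pi$, and Theorem~\ref{thm:deruelle} applies. In these cases
$\Gamma_\sigma$ is trivial.

If $m\ge3$, then $L_\sigma$ is a $1$-polyhedral space without boundary, with
curvature at least $1$ and dimension $m-1<n$. By induction it is an orbifold, and
it carries approximating metrics $h_j$ with $\cosec\ge1$. This orbifold is a
quotient of a sphere by a finite group $\Gamma_\sigma$. For $m\ge4$ this follows
from Theorem~\ref{thm:BW}; for $m=3$ the orbifold is a smooth positively curved
surface.

Lift $h_j$ to the sphere. A subsequence of the lifts converges, together with the
action of $\Gamma_\sigma$, to a space $S$ with $S/\Gamma_\sigma=L_\sigma$. In
particular there is no collapse. A point of $L_\sigma$ with trivial local group has
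an evenly covered neighborhood. For large $j$, this neighborhood contains the
$h_j$-ball of some fixed radius about the point. So the preimages of the point stay
apart, and the limit action is free over it. Proposition~\ref{prop:cones} now proves
the claim.

Write $g_\sigma(t)$ and $u_{\sigma,t}$ for the flow and the potential on
$E_\sigma$. Both are $\Gamma_\sigma$-invariant. Indeed, by
Proposition~\ref{prop:locality} and \eqref{eq:fold}, each $\gamma\in\Gamma_\sigma$
is smooth and $\gamma^*g_\sigma(t)\approx g_\sigma(t)$. Also, $\gamma$ commutes with
dilations. Hence for each $\xi\in E_\sigma$,
\[|\gamma^*g_\sigma(1)-g_\sigma(1)|_{g_\sigma(1)}(\xi)
=|\gamma^*g_\sigma(t)-g_\sigma(t)|_{g_\sigma(t)}(\delta_{\sqrt t}\,\xi)\to0
\quad\text{as}\quad t\to0.\]
So $\gamma$ preserves the flow. By \eqref{eq:u-r}, it preserves the potential.

\parit{Gluing.}
If $\kappa=0$, set $\cA=P$, and let $V_\sigma$ be the affine hull of $\sigma$.

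If $\kappa=\pm1$, place each simplex $\sigma$ in the quadric
$\langle z,z\rangle=\kappa$ of a Euclidean or Minkowski space $V_\sigma$ of
dimension $\dim\sigma+1$. Glue the cones spanned by the simplices and remove the
origin. We get a space $\cA\cong P\times(0,\infty)$. It comes with dilations and
with the function $q(z)=\langle z,z\rangle$, and $P=\{q=\kappa\}$.

In either case, let $U_\sigma\subset\cA$ be the part that lies over the open star of
$\sigma$. Orthogonal decomposition in each simplex identifies $U_\sigma$ with an
open subset of $V_\sigma\times K_\sigma$. We use its preimage in
$V_\sigma\times E_\sigma$, with the group $\Gamma_\sigma$, as an orbifold chart. In
this chart, with $v\in V_\sigma$, put
\[G_\sigma(t)=\langle dv,dv\rangle+g_\sigma(t),\qquad
q_{\sigma,t}=\langle v,v\rangle+2u_{\sigma,t}.\]
The function $q_{\sigma,t}$ is used only if $\kappa\ne0$.

Let us check that the charts are compatible. Suppose that $y\in U_\sigma$ lies over
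the relative interior of a simplex $\tau$; then $\tau\supset\sigma$. It suffices to
compare the charts of $\sigma$ and $\tau$ at points over $y$. We have an orthogonal
splitting $V_\tau=V_\sigma\times W$, where $W$ is Euclidean. Near the point given by
$y$, the cone $K_\sigma$ is identified with $W\times K_\tau$.
Lemma~\ref{lem:lift} lifts this identification, near any preimage, to an isometry
$\iota$ from a ball in $E_\sigma$ to a ball in $W\times E_\tau$.

The latter ball is centered on $W\times\{p\}$, so it is conical. By
Proposition~\ref{prop:locality} and \eqref{eq:fold}, on a smaller ball $\iota$ is a
diffeomorphism that matches the two flows up to a negligible error. The transition
map is the product of $\iota$ with the identity of $V_\sigma$. Thus $\cA$ is a
smooth orbifold, and $G_\sigma(t)\approx G_\tau(t)$ on overlaps. By \eqref{eq:u-r},
\[q_{\sigma,t}=q+\int_0^t4s\Sc_{G_\sigma(s)}\,ds;\]
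so $q_{\sigma,t}\approx q_{\tau,t}$ as well. Nontrivial local groups occur only over
simplices of codimension at least $3$.

A smooth partition of unity, independent of $t$, now gives a tensor field $G(t)$ and
a function $q_t$ on $\cA$ such that in every chart
\begin{equation}\label{eq:glued}
G(t)\approx G_\sigma(t),\qquad q_t\approx q_{\sigma,t}.
\end{equation}
On each compact set and for small $t$, the tensor $G(t)$ is a metric. It is
Riemannian if $\kappa\ge0$ and Lorentzian if $\kappa=-1$. Its connection and
curvature differ negligibly from those of $G_\sigma(t)$.

\parit{The Euclidean case.}
Let $\kappa=0$ and $\cO=\cA$. Each $G_\sigma(t)$ is a Ricci flow, so the error
$\mathcal E=\partial_tG+2\Ric_G$ is negligible.

For small $s>0$, solve the Ricci--DeTurck equation with background $G(t)$:
\[\partial_t\tilde g=-2\Ric_{\tilde g}+\mathcal L_Y\tilde g,\qquad
Y=\operatorname{tr}_{\tilde g}(\nabla^{\tilde g}-\nabla^G),\qquad
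\tilde g(s)=G(s).\]
Take norms and derivatives with respect to $G(t)$. The difference
$\beta=\tilde g-G$ satisfies
\[\partial_t\beta=\tilde g^{ab}\nabla_a\nabla_b\beta+\Rm_G*\beta
+\nabla\beta*\nabla\beta-\mathcal E,\]
where the coefficients of the $*$-products are smooth functions of $\beta$. For a
small constant $\eps_n>0$, the solution continues as long as $|\beta|\le\eps_n$, and
it satisfies $|\nabla^k\beta|\le C_kt^{-k/2}$ for $t\ge2s$. These are the standard
interior estimates \cite{shi,simon}, applied at the scale $\sqrt t$.

While $|\beta|\le\eps_n$, the gradient terms in the equation for $|\beta|^2$ have a
nonpositive sum. Hence
\[(\partial_t-\tilde g^{ab}\nabla_a\nabla_b)|\beta|^2
\le\tfrac Ct|\beta|^2+t|\mathcal E|^2.\]
The maximum principle gives
\[|\beta|^2(t)\le\int_0^t(t/\theta)^C\,\theta\max|\mathcal E(\theta)|^2\,d\theta
=O(t^\infty),\]
uniformly in $s$. So the solutions exist up to a time $T>0$ independent of $s$.
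Letting $s\to0$ along a subsequence, we get a solution $\tilde g\approx G$ on
$(0,T)$.

Its vector field $Y$ is negligible. Therefore $-Y$ can be integrated from $t=0$ to
diffeomorphisms $\Phi_t\approx\mathrm{id}$. Then $g(t)=\Phi_t^*\tilde g(t)$ is a
Ricci flow with $g(t)\approx G(t)$. In particular, it has $|\Rm|\le C/t$ and
$\ell=O(t^\infty)$. By Lemma~\ref{lem:ell}, the function $t^{-C}\max\ell$ is
nonincreasing for some $C$. It tends to $0$ as $t\to0$, so $\ell\equiv0$. Thus
$g(t)$ has $\cosec\ge0$. Set $h_t=g(t)$.

\parit{The hypersurfaces.}
Let $\kappa=\pm1$. We work in the compact region $\frac12\le\kappa q\le2$. The
dilations of $\cA$ are generated by a smooth vector field $X$; in a chart,
$X=v+\nabla u_\sigma$. Let $N$ be the $G(t)$-gradient of $\frac12q_t$. By
\eqref{eq:soliton}, \eqref{eq:u-r} and \eqref{eq:glued},
\begin{gather*}
N\approx X,\qquad\tfrac12\nabla^2q_t\approx G+2t\Ric_G,\\
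q_t=q+O(t),\qquad G(N,N)=q+O(t),\qquad Xq_t=2q+O(t).
\end{gather*}
So for small $t$ the hypersurface $\Sigma_t=\{q_t=\kappa\}$ meets each ray exactly
once, and transversally. Projection along the rays identifies all $\Sigma_t$ with
one smooth orbifold $\cO$, whose underlying space is $P$. Let $h_t$ be the
restriction of $G(t)$ to $\Sigma_t$.

If $\kappa=-1$, we measure tensors in a chart using $g_\sigma(t)$ and an auxiliary
Euclidean norm on $V_\sigma$. The normal $N$ is bounded in this norm, and
$G(N,N)\to-1$ on $\Sigma_t$. Hence $h_t$ is positive definite, and uniformly
equivalent to the restriction of the auxiliary metric.

For both signs of $\kappa$, set
\[b=\tfrac12\nabla^2q_t|_{\Sigma_t},\qquad B=2t\Ric_G|_{\Sigma_t}+th_t.\]
Then $0\le B\le Ch_t$ and $b=h_t+B+O(t)$. The Gauss equation reads
\[\Rm_{h_t}=\Rm_G|_{\Sigma_t}+\frac{b\wedge b}{G(N,N)}.\]
Up to $O(t^\infty)$, the first term is a pullback of $\Rm_{g_\sigma(t)}\in\cC$.
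Therefore
\begin{equation}\label{eq:gauss}
\Rm_{h_t}\succeq\kappa\,(h_t+B)\wedge(h_t+B)-Ct\,I.
\end{equation}

If $\kappa=1$, then \eqref{eq:wedge} shows that $h_t$ has $\cosec\ge1-Ct$. Rescaling
by a factor that tends to $1$ gives $\cosec\ge1$.

\parit{The hyperbolic case.}
If $\kappa=-1$, then $B$ enters \eqref{eq:gauss} with the wrong sign, and it need
not be small. To compensate, we construct a smooth function $\phi$ on $\Sigma_t$
such that
\begin{equation}\label{eq:phi}
|\phi|+|d\phi|\le C\sqrt t,\qquad\nabla^2\phi\le-B+C\sqrt t\,h_t.
\end{equation}

Since $g_\sigma(t)$ has $\Sec\ge0$, the function $\frac12d_t(p,\cdot)^2$ has second
derivative at most $1$ along unit speed geodesics. By Greene--Wu smoothing
\cite{GW}, on a fixed large ball it is a uniform limit of smooth functions with
Hessian at most $(1+t)g_\sigma(t)$. Take one that is $t$-close to it, average over
$\Gamma_\sigma$, and subtract $u_{\sigma,t}$. By \eqref{eq:soliton} and
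\eqref{eq:u-d}, the resulting function $\phi_\sigma$ satisfies
\[|\phi_\sigma|\le C\sqrt t,\qquad
\nabla^2\phi_\sigma\le-2t\Ric+t\,g_\sigma(t)\le t\,g_\sigma(t).\]
Following a geodesic of unit length in the direction of $-\nabla\phi_\sigma$, we
deduce that $|d\phi_\sigma|\le C\sqrt t$ on the ball with radius smaller by $1$.

Regard $\phi_\sigma$ as a function on the chart. For any function $F$ on a chart,
\begin{equation}\label{eq:restrict}
\nabla^2_{h_t}F=\nabla^2_GF|_{\Sigma_t}-\frac{NF}{G(N,N)}\,b.
\end{equation}
So $\phi_\sigma$ satisfies \eqref{eq:phi} on the part of $\Sigma_t$ in any fixed
compact subset of $U_\sigma$.

To patch these functions, take $y\in P$, and let $\sigma$ be the simplex that
contains $y$ in its relative interior. Consider $\zeta(|v-y|^2+2u_{\sigma,t})$,
where $|\cdot|$ is the auxiliary norm and $\zeta\ge0$ is a bump function with
$\zeta(0)>0$. Choose the support of $\zeta$ so small that this function is supported
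in a fixed compact subset of $U_\sigma$. By \eqref{eq:soliton} and
\eqref{eq:restrict}, its gradient and Hessian on $\Sigma_t$ are bounded
independently of $t$.

By compactness of $P$, finitely many of these functions have a sum that is bounded
away from zero on $\Sigma_t$ for all small $t$. Dividing by the sum, we get a
partition of unity $\chi_i$ with uniformly bounded gradients and Hessians. Then
$\phi=\sum\chi_i\phi_{\sigma_i}$ satisfies \eqref{eq:phi}.

Fix a constant $\Lambda$ such that $B\le(\Lambda-1)h_t$ for all small $t$, and put
$\psi=\Lambda\phi$. The formula for a conformal change, together with
\eqref{eq:gauss} and \eqref{eq:phi}, gives
\begin{align*}
e^{-2\psi}\Rm_{e^{2\psi}h_t}
&=\Rm_{h_t}-2h_t\wedge\bigl(\nabla^2\psi-d\psi^2+\tfrac12|d\psi|^2h_t\bigr)\\
&\succeq-(h_t+B)\wedge(h_t+B)+2\Lambda\,h_t\wedge B-C\sqrt t\,I\\
&\succeq-(1+C\sqrt t)\,I.
\end{align*}
The last step follows from \eqref{eq:wedge}, because the eigenvalues $B_i$ of $B$
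satisfy $\Lambda(B_i+B_j)\ge B_i+B_j+B_iB_j$. Since $\psi=O(\sqrt t)$, rescaling
$e^{2\psi}h_t$ by a factor $1+O(\sqrt t)$ gives a metric with $\cosec\ge-1$.

\parit{Convergence of distances.}
The rescalings and the conformal factor above tend uniformly to $1$. So it suffices
to treat $h_t$. We claim that, for each $\eps>0$, each point $y\in P$ has a
neighborhood on which
\begin{equation}\label{eq:local}
|d_{h_t}-d_P|\le\eps\,d_P+o(1)\quad\text{uniformly as}\quad t\to0.
\end{equation}
For $\kappa=0$ this follows from \eqref{eq:dist}, since $h_t\approx G_\sigma(t)$.

For $\kappa=\pm1$, let $\sigma$ contain $y$ in its relative interior. Write
$V_\sigma=\RR y\oplus y^\perp$, with coordinates $(z,v')$. Then
$q_t\approx\kappa z^2+|v'|^2+2u_{\sigma,t}$. Fix a small $\rho>0$. For small $t$,
the part of $\Sigma_t$ near $y$ is a graph with $|dz|\le C\rho$ over the $\rho$-ball
about $(0,p)$ in $y^\perp\times E_\sigma$. So projection along $y$ changes lengths
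by a factor $1+O(\rho^2)$. The same holds for the projection of $P$ to
$y^\perp\times K_\sigma$. The identification of $\Sigma_t$ with $P$ moves each point
by a dilation with factor $1+O(t)$. Now \eqref{eq:dist} gives \eqref{eq:local} on
the ball of radius $\rho/10$, provided $\rho$ is small enough.

Take a finite cover by such neighborhoods, with $\eps<\frac14$, and let $\delta$ be
less than its Lebesgue number. Cut a shortest path of $P$ into a bounded number of
pieces of length at most $\delta$. This gives $d_{h_t}\le(1+\eps)d_P+o(1)$ on all of
$P$. Next, cut a shortest path of $h_t$ at successive points at $d_P$-distance
$\delta$, the last step being possibly shorter. Each full step has $h_t$-length at
least $\delta/2$, so the number of steps is bounded. This gives
$d_{h_t}\ge(1-\eps)d_P-o(1)$. Parts (a) and (b) follow for spaces without boundary.

\parit{Spaces with boundary.}
If $P$ has boundary, pass to its double. It is a $\kappa$-polyhedral space without
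boundary and with curvature at least $\kappa$. After a subdivision, its reflection
$\gamma$ is simplicial.

The compatibility argument works for any choice of local models. So the images of
our charts under $\gamma$ are compatible with the original charts. Hence $\gamma$ is
smooth, $\gamma^*G\approx G$, and $q_t\circ\gamma\approx q_t$. Replace $G$, $q_t$,
and then $\phi$ by their $\gamma$-averages. This keeps \eqref{eq:glued} and
\eqref{eq:phi}. The Ricci--DeTurck solutions starting at time $s$ are then invariant
by uniqueness. Thus all the metrics constructed above are invariant. They descend to
the quotient orbifold, whose underlying space is $P$.

\parit{The manifold criterion.}
Suppose that all links of $P$ are spheres; in particular, $P$ has no boundary. Let
$\sigma$ have codimension at least $3$. The links of $L_\sigma$ are links of $P$. By
induction, the orbifold structure on $L_\sigma$ is that of a manifold. This manifold
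is simply connected, so $\Gamma_\sigma$ is trivial. Thus all local groups of $\cO$
are trivial.

Finally, each link of $P$ is an iterated space of directions. So the remaining
statements of (c) follow from (a) and Theorem~\ref{thm:kapovitch}.
\qeds

\end{document}
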